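\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\one}{\mathbf{1}}

\title{Exactly Critical and Asymmetric Fourier Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
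We extend the Radchenko--Viazovska interpolation theorem to nodes governed by an arbitrary sufficiently regular pair of Young conjugate functions. At exactly the critical density, we prove that restricting a function and its Fourier transform to the nodes is a Fredholm operator, and we compute its index. A change of finitely many nodes then gives an interpolation formula without redundancy. The result covers the nodes $(pn/2)^{1/p}$ and $(qn/2)^{1/q}$ for all conjugate exponents, the Bondarenko--Radchenko--Seip pair with Gram points in place of zeta zeros, and pairs arbitrarily close to the Shannon--Whittaker pair.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Fourier transform is normalized by
\[
\hat f(\xi):=\int_\R f(x)e^{-2\pi ix\xi}\,dx .
\]
We write $\|\cdot\|$ for the $L^2$ norm, $\cS$ for the Schwartz space, and $\fs$ for the space of rapidly decreasing sequences, with norms $|c|_N:=\sup_{n\ge0}(1+n)^N|c_n|$.

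The Shannon--Whittaker formula recovers a function with spectrum in $[-\frac12,\frac12]$ from its values on $\Z$, and none of these values is superfluous. Radchenko and Viazovska found a counterpart in which both $f$ and $\hat f$ are sampled on discrete sets.

\begin{theoremx}[Radchenko--Viazovska {\cite[Theorems 1, 2 and Section 7]{RV}}]\label{thm:RV}
Consider the map $f\mapsto\big((f(\sqrt n))_{n\ge0},(\hat f(\sqrt n))_{n\ge0}\big)$.
\begin{itemize}
\item[(i)] It is an isomorphism from the even Schwartz functions onto the hyperplane in $\fs\times\fs$ defined by the Poisson summation formula.
\item[(ii)] On odd Schwartz functions, its kernel is spanned by $\sin(\pi x^2)/\sinh(\pi x)$. Its range contains all finitely supported data whose two entries with $n=0$ vanish.
\end{itemize}
\end{theoremx}

Recall that $(\Lambda,M)$ is a \emph{Fourier uniqueness pair} for a space of functions if $f|_\Lambda=0$ and $\hat f|_M=0$ force $f=0$ in that space. Theorem~\ref{thm:RV} gives much more than uniqueness, since the data can also be prescribed freely, up to one relation.

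\begin{definition}[Exact interpolation pair]
A pair of sequences $(\Lambda,M)$ is an \emph{exact interpolation pair} for a Fr\'echet space $\mathcal X\subset\cS$ if $f\mapsto(f|_\Lambda,\hat f|_M)$ is an isomorphism of $\mathcal X$ onto $\fs\times\fs$.
\end{definition}

For such a pair, the preimages $g_\lambda,k_\mu$ of the unit vectors satisfy
\begin{equation}\label{eq:formula}
f=\sum_{\lambda\in\Lambda}f(\lambda)g_\lambda+\sum_{\mu\in M}\hat f(\mu)k_\mu\qquad(f\in\mathcal X),
\end{equation}
with convergence in $\mathcal X$, and uniqueness is lost if a single node is removed. We will show that exact interpolation pairs exist along the whole range of asymmetry between the two classical formulas.

\section{Prior results}
Kulikov \cite{Ku} proved, under mild growth assumptions, that an interpolation formula on $\R$ requires
\begin{equation}\label{eq:kulikov}
|\Lambda\cap[-R_1,R_1]|+|M\cap[-R_2,R_2]|\ge 4R_1R_2-C\log^2(4R_1R_2),\qquad R_1,R_2\ge1 .
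\end{equation}
We call the difference between the left-hand side and $4R_1R_2$ the \emph{excess}. The critical density for power-like nodes was found by Kulikov, Nazarov, and Sodin.

\begin{theoremx}[Kulikov--Nazarov--Sodin \cite{KNS}]\label{thm:KNS}
Let $\frac1p+\frac1q=1$ with $1<p<\infty$, and let $(\lambda_j)_{j\in\Z}$ and $(\mu_j)_{j\in\Z}$ be increasing and unbounded in both directions. If the upper limits of $|\lambda_j|^{p-1}(\lambda_{j+1}-\lambda_j)$ and $|\mu_j|^{q-1}(\mu_{j+1}-\mu_j)$ are both less than $\frac12$, then the sequences form a uniqueness pair for $\cS$. If the lower limits both exceed $\frac12$, then they do not.
\end{theoremx}

\subsection{The gap between critical density and bounded excess}
The borderline example in Theorem~\ref{thm:KNS} consists of the nodes $\pm(pn/2)^{1/p}$ and $\pm(qn/2)^{1/q}$. For $p=2$ it is described by Theorem~\ref{thm:RV}. That theorem survives rapidly decaying perturbations of the nodes, as shown by Ramos and Sousa \cite{RS} and by Cassese and Ramos \cite{CR}, who also used Fredholm operators. See \cite{BBRSS} for a detailed study of its basis functions.

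Lysen \cite{Ly} constructed uniqueness pairs of critical density for every $p$. His conditions have the form
\[
S(|\lambda_j|+\tilde d)(\lambda_{j+1}-\lambda_j)\le\tfrac12,\qquad S^{-1}(|\mu_j|+d)(\mu_{j+1}-\mu_j)\le\tfrac12 ,
\]
where $S$ belongs to a class containing $x^{p-1}$ for $p\ge 2$. Because of the positive shifts, the excess of these pairs is at least of order $S(R_1)$. The interpolation formulas in \cite{KNS} and \cite{Ly} need a fixed proportion of additional nodes. This leaves the following question.
\begin{center}
\textit{Does Theorem~\ref{thm:RV} have an analogue at the borderline nodes when $p\ne2$?}
\end{center}

\subsection{The gap between arithmetic and asymmetry}
Bondarenko, Radchenko, and Seip \cite{BRS} found an interpolation formula whose nodes are the numbers $\frac{\log n}{4\pi}$ and the nontrivial zeros of the zeta function. Like Theorem~\ref{thm:RV}, it comes from modular forms. Lysen \cite{Ly} showed by analytic means that uniqueness pairs can be as asymmetric as this one, and far more so, but his pairs have unbounded excess.
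\begin{center}
\textit{Does exact interpolation depend on arithmetic, and how asymmetric can it be?}
\end{center}

Theorem~\ref{thm:main} addresses both questions. Its proof starts from the Poincar\'e--Wirtinger inequality, whose use in this subject is due to \cite{KNS} and was developed in \cite{Ly}. At the exact critical density that inequality leaves no margin. We use it instead to show that $f$ concentrates near the curve $|\xi|=S(|x|)$ in the time-frequency plane. On that curve, the two sets of nodes impose incompatible phases. Modular forms enter only through Theorem~\ref{thm:RV}, which serves as the starting point of an index computation.

\section{Exact criticality}
\begin{definition}[Admissible]\label{def:adm}
Let $S$ be an increasing homeomorphism of $[0,\infty)$, and put $T:=S^{-1}$. We call $S$ \emph{admissible} if there are constants $s_0\ge1$, $0<\delta<1$ and $C_k>0$ such that $\ell(s):=\frac{d}{ds}T(e^s)$ is smooth for $s\ge s_0$ and satisfies
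\[
\ell(s)\ge C_0^{-1}e^{-(1-\delta)s},\qquad |\ell^{(k)}(s)|\le C_k\ell(s)\quad(k\ge1)
\]
on that half-line.
\end{definition}
Thus $\ell(s)$ is the scale on which $S$ varies when $S\approx e^s$. For $s\ge s_0+1$ and $r\ge0$, the definition gives
\begin{equation}\label{eq:basic}
e^{-Cr}\le\frac{\ell(s+r)}{\ell(s)}\le e^{Cr},\qquad \ell(s)\lesssim T(e^s)\lesssim e^{Cs}.
\end{equation}
In particular, $S$ grows at least like a positive power. Let $\cS_S$ be the Fr\'echet space of functions for which all the norms
\[
\|f\|_N:=\big\|(1+S(|x|))^Nf\big\|+\big\|(1+|\xi|)^N\hat f\big\|
\]
are finite. Then $\cS_S\subset\cS$, with equality if $S$ has polynomial growth. We denote the even and odd subspaces by $\cS_S^+$ and $\cS_S^-$.

\begin{definition}[Exactly critical]\label{def:crit}
Let $S$ be admissible, let $\varphi$ be any primitive of $S$, and let $\varphi^*(\xi):=\xi T(\xi)-\varphi(T(\xi))$ be its Young conjugate, which is a primitive of $T$. Two sequences $\Lambda=(\lambda_n)_{n\ge0}$ and $M=(\mu_n)_{n\ge0}$ in $[0,\infty)$ are \emph{exactly critical with shift $b$} if
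\begin{equation}\label{eq:nodes}
2\varphi(\lambda_n)=n,\qquad 2\varphi^*(\mu_n)=n+\beta(\log\mu_n)
\end{equation}
for all large $n$. Here $\beta$ is smooth and bounded, $\beta(s)\to b$, and $\beta^{(k)}(s)=O(1/s)$ for $k=1,2,3$ as $s\to\infty$.
\end{definition}
The main example is
\[
2\int_0^{\lambda_n}S=n+b_1,\qquad 2\int_0^{\mu_n}S^{-1}=n+b_2,
\]
which has shift $b_1+b_2$. Since $S(\lambda_n)$ and $\mu_n$ grow at least like powers of $n$, the \emph{restriction map}
\[
\cR f:=\big((f(\lambda_n))_{n\ge0},(\hat f(\mu_n))_{n\ge0}\big)
\]
is continuous from $\cS_S$ to $\fs\times\fs$. Put $\theta_+:=\frac14$ and $\theta_-:=\frac34$.

\begin{theorem}\label{thm:main}
Let $S$ be admissible, and let $(\Lambda,M)$ be exactly critical with shift $b$. Fix a sign and suppose that $b-\theta_\pm\notin\Z$. Then $\cR:\cS_S^\pm\to\fs\times\fs$ has finite-dimensional kernel and closed range of finite codimension, and
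\[
\dim\ker\cR-\operatorname{codim}\operatorname{ran}\cR=\lfloor b-\theta_\pm\rfloor .
\]
\end{theorem}

In particular, the index does not depend on $S$.

\begin{corollary}\label{cor:exact}
Under the assumptions of Theorem~\ref{thm:main}, one can delete finitely many nodes and add finitely many points to $\Lambda$ so as to obtain an exact interpolation pair for $\cS_S^\pm$. The number of added points minus the number of deleted nodes is $\lfloor b-\theta_\pm\rfloor$.

If $b\notin\frac14+\frac12\Z$, then a finite modification of $(\Lambda\cup-\Lambda,M\cup-M)$ is an exact interpolation pair for $\cS_S$ and a uniqueness pair for $\cS$.
\end{corollary}
\begin{proof}
The range is closed and the finitely supported sequences are dense, so finitely many unit vectors span a complement of the range. Deleting the corresponding nodes makes the map surjective and does not change its kernel. Now add $\dim\ker\cR$ points that separate the kernel. The resulting map is bijective, and hence is an isomorphism by the open mapping theorem.

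Splitting $f$ into its even and odd parts shows that restriction to the symmetric sets is Fredholm on $\cS_S$, so the same argument applies there. Finally, suppose that $f\in\cS$ vanishes at $\pm\lambda_n$ for all large $n$. The spacing of these zeros near $x$ is $O(1/S(|x|))$. The remainder formula for Lagrange interpolation at $N$ consecutive zeros gives $f(x)=O(S(|x|)^{-N})$ for every $N$, so $f\in\cS_S$.
\end{proof}

\begin{remark}
The excess of the symmetric pairs in Corollary~\ref{cor:exact} equals
\[
4\big(\varphi(R_1)+\varphi^*(R_2)-R_1R_2\big)+O(1).
\]
By the equality case of Young's inequality, it is \emph{bounded} along the whole curve $R_2=S(R_1)$. Thus the main term in \eqref{eq:kulikov} is attained there up to a bounded error.
\end{remark}

The analytic core of Theorem~\ref{thm:main} is a sampling inequality, which we need with uniform constants. We call a family of exactly critical pairs \emph{uniform} if the following can be chosen in common:
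\begin{itemize}
\item the constants in Definition~\ref{def:adm}, and upper bounds for $T(e^{s_0})$, $\ell(s_0)$, $|\varphi(0)|$ and $\sup|\beta|$;
\item the index from which \eqref{eq:nodes} holds;
\item for $s\ge s_0$, the constants in $\beta^{(k)}(s)=O(1/s)$ and a positive lower bound for $\operatorname{dist}(\beta(s),\theta_\pm+\Z)$.
\end{itemize}

\begin{proposition}\label{prop:sampling}
Under the assumptions of Theorem~\ref{thm:main}, for every $N$ there are $N'$ and $C$ such that
\[
\|f\|_N\le C\big(|\cR f|_{N'}+\|f\|\big),\qquad f\in\cS_S^\pm .
\]
The same $N'$ and $C$ work for all members of a uniform family.
\end{proposition}

\section{Degrees of asymmetry}
\subsection{Powers}
The function $S(x)=x^{p-1}$ is admissible, and $\cS_S=\cS$.

\begin{corollary}\label{cor:powers}
Let $1<p<\infty$ and $\frac1p+\frac1q=1$, and put $\lambda_n=(pn/2)^{1/p}$ and $\mu_n=(qn/2)^{1/q}$ for $n\ge0$.
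\begin{itemize}
\item[(i)] Exchanging finitely many points of $(\{\pm\lambda_n\},\{\pm\mu_n\})$ for equally many others produces an exact interpolation pair for $\cS$.
\item[(ii)] There are sequences $(c_n)$ and $(d_n)$ of polynomial growth, not both zero, such that
\[
\sum_{n\ge0}c_nf(\lambda_n)=\sum_{n\ge0}d_n\hat f(\mu_n)\qquad\text{for all even }f\in\cS .
\]
\item[(iii)] There is a nonzero odd $f\in\cS$ with $f(\lambda_n)=\hat f(\mu_n)=0$ for all $n$.
\item[(iv)] If $p$ is sufficiently close to $2$, then $\cR$ is an isomorphism from the even Schwartz functions onto the hyperplane defined by \textup{(ii)}.
\end{itemize}
\end{corollary}
\begin{proof}
The shift is $0$, so the index is $-1$ for both parities. For even functions this gives (ii). For odd functions the two entries with $n=0$ vanish identically. Omitting them raises the index to $1$, which gives (iii). The total index on $\cS$ is therefore $0$, and (i) follows as in Corollary~\ref{cor:exact}. The pairs with $\frac32\le p\le3$ form a uniform family, so (iv) follows from Theorem~\ref{thm:RV}(i) and Lemma~\ref{lem:limit}(ii) below.
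\end{proof}

\subsection{Gram points}
Let $\vartheta(t)=\arg\Gamma(\frac14+\frac{it}2)-\frac t2\log\pi$ be the Riemann--Siegel function. The Gram points $10<g_0<g_1<\cdots$ are defined by $\vartheta(g_n)=\pi n$. They are the standard regular model for the ordinates of the zeta zeros, and they can take the place of those zeros in interpolation.

\begin{corollary}\label{cor:gram}
Let $\mathcal X$ be the space of even Schwartz functions that decay faster than every exponential. The map
\[
f\mapsto\Big(\big(f(\tfrac{\log n}{4\pi})\big)_{n\ge1},\ \big(\hat f(g_n)\big)_{n\ge0}\Big)
\]
is Fredholm of index $0$ from $\mathcal X$ to $\fs\times\fs$. After finitely many nodes are exchanged for equally many others, it is an isomorphism and \eqref{eq:formula} holds.
\end{corollary}
\begin{proof}
Choose $S$ and $\varphi$ with $S(x)=2\pi e^{4\pi x}$ and $2\varphi(x)=e^{4\pi x}-1$ for $x\ge1$. For large arguments, $\ell$ is constant and $2\varphi^*(\xi)=\frac{\xi}{2\pi}\log\frac{\xi}{2\pi e}+1$. By Stirling's formula, $2\varphi^*(\xi)-\vartheta(\xi)/\pi=\frac98+O(1/\xi)$, and this expansion may be differentiated. Hence $\lambda_n=\frac{\log(n+1)}{4\pi}$ and $\mu_n=g_n$ are exactly critical with shift $\frac98$. The index is $\lfloor\frac98-\frac14\rfloor=0$.
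\end{proof}

\subsection{Approaching Shannon--Whittaker}
Admissibility puts no upper bound on the growth of $S$. Indeed, take
\[
\ell(s)=e^{-s/2}+\sum_{k\ge1}\exp\Big(-\sqrt{1+(s-s_k)^2}\Big).
\]
Then Definition~\ref{def:adm} holds, and $T$ tends to infinity as slowly as we wish if $s_k\to\infty$ fast enough. Corollary~\ref{cor:exact} therefore gives exact interpolation pairs in which the density $2T$ of $M$ grows arbitrarily slowly. The Shannon--Whittaker formula corresponds to constant density.

\begin{remark}
Our argument does not identify the finitely many nodes that may have to be changed. In particular, we do not know whether Corollary~\ref{cor:powers}(iv) holds for every $p$. The results of \cite{KNS} and \cite{Ly} allow irregular nodes and less regular functions, so they are not contained in Theorem~\ref{thm:main}.
\end{remark}

\section{Proof of Proposition~\ref{prop:sampling}}
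Fix $\varepsilon=\pm1$ and $f\in\cS_S$ with $f(-x)=\varepsilon f(x)$. The points $-\lambda_n$ and $-\mu_n$ may then also be used as nodes. Constants depend only on the data of a uniform family and on auxiliary parameters and cutoffs. They never depend on $f$ or on the level $s$ introduced below.

\subsection{Localization}
Let $X$ be multiplication by $x$, and let $D=\frac1{2\pi i}\frac d{dx}$. For a large integer $s$, put
\[
\ell=\ell(s),\quad t=T(e^s),\quad h=h_s=\frac1{e^s\ell},\qquad A=\log S(|X|)-s,\quad B=\log|D|-s .
\]
Then $e^{-Cs}\lesssim h\lesssim e^{-\delta s}$ and $\ell\lesssim t$. For fixed $L\ge1$, the set $\{|A|\le L\}$ consists of two intervals of length $\asymp\ell$, on which the nodes have spacing $\asymp e^{-s}$. The set $\{|B|\le L\}$ consists of two intervals of length $\asymp e^s$, on which the nodes have spacing $\asymp1/t$.

Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[2,\infty)$, and $\chi'>0$ on $(0,2)$. Define
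\[
E_s:=\|(\chi(A)-\chi(B))f\|^2,\qquad m_s:=\|\one_{A\ge0}f\|^2+\|\one_{B\ge0}f\|^2 .
\]
Replacing $A,B$ by $A-k,B-k$ gives $E_{s+k}$ and $m_{s+k}$. The quantity $m_s$ is the mass of $f$ above level $s$. The quantity $E_s$ measures how far $f$ is from being concentrated on $|\xi|=S(|x|)$ at that level.

Fix $N_0$ such that $\|f\|_{H^1}+\|\hat f\|_{H^1}\lesssim\|f\|_{N_0}$, and put
\[
\cD_{K}:=\|f\|^2+|\cR f|_K^2+|\cR f|_K\|f\|_{N_0}.
\]
We write $\cN_s$ for a \emph{negligible} quantity. This means that for every $K$ it is $O(e^{-Ks}\cD_{K'})$ for some $K'$ depending on $K$. For instance, $O(h^\infty)\|f\|^2$ is negligible. So is $e^{Cs}d(d+\|f\|_{N_0})$, where $d$ is the largest modulus of a sample taken in $\{|A|\le L\}$ or $\{|B|\le L\}$, because the nodes in these sets have index $n\gtrsim e^{\delta s}$.

A \emph{multiplier} is an operator $u(A)$ or $u(B)$, where $u$ is real, smooth, and constant near $\pm\infty$. We let $u$ depend on $s$, provided that $u$, its derivatives and the support of $u'$ stay bounded. For compactly supported $u$ we also allow
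\[
u_\pm(A):=u(A)\one_{\pm x>0},\qquad u_\pm(B):=u(B)\one_{\pm\xi>0}.
\]
The substitution $x=\ell y$ turns $e^{-s}D$ into $hD_y$. By Definition~\ref{def:adm}, it turns multipliers into semiclassical operators whose symbols are uniformly bounded together with all derivatives. We use the standard Weyl calculus for such operators \cite[Chapter 4]{Z}, and the following inequality.

\begin{theoremx}[Fefferman--Phong \cite{FP}, {\cite[Theorem 18.6.8]{H}}]\label{thm:FP}
If $p\ge0$ is smooth on $\R^2$ and is bounded together with all its derivatives, then $p^w(y,hD_y)\ge-Ch^2$ for $0<h\le1$. The constant $C$ depends on finitely many of these bounds.
\end{theoremx}

Let $P$ be a noncommutative polynomial in multipliers with real coefficients. Its \emph{principal symbol} $p$ is obtained by replacing $A$ and $B$ by commuting variables $\sigma$ and $\tau$, separately in each quadrant of the $(x,\xi)$-plane.

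\begin{lemma}\label{lem:garding}
Let $L\ge1$ be an integer.
\begin{itemize}
\item[(i)] Suppose that $P$ is self-adjoint, that $p\ge0$, and that each monomial of $P$ has a factor vanishing on $(-\infty,-L]$. Then $\langle Pf,f\rangle\ge-Ch^2m_{s-L-2}-\cN_s$.
\item[(ii)] Suppose that $p=0$ when $\sigma=\tau$, and that each monomial of $P$ has a factor supported in $[-L,L]$. Then
\[
\|Pf\|^2\lesssim\sum_{|k|\le L+2}E_{s+k}+h^2m_{s-L-4}+\cN_s .
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) The term of order $h$ in the Weyl symbol of $P$ is purely imaginary, so it vanishes by self-adjointness. Theorem~\ref{thm:FP} therefore gives $P\ge-Ch^2$. Let $\Pi=u(A)u(B)$, where $0\le u\le1$, $u=1$ on $(-\infty,-L-2]$, and $u=0$ on $[-L-1,\infty)$. By disjointness of supports, $P\Pi=O(h^\infty)$. Hence
\[
\langle Pf,f\rangle=\langle P(1-\Pi)f,(1-\Pi)f\rangle+O(h^\infty)\|f\|^2 ,
\]
and $\|(1-\Pi)f\|^2\le2m_{s-L-2}$.

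(ii) We have $|p|\lesssim\min\{1,|\sigma-\tau|\}$, and $p=0$ unless $\sigma$ or $\tau$ lies in $[-L,L]$. Since $\sum_{|k|\le L+2}\chi'(r-k)$ is positive on $[-L-1,L+1]$, it follows that
\[
p^2\le C\sum_{|k|\le L+2}(\chi(\sigma-k)-\chi(\tau-k))^2 .
\]
Apply (i) to $C\sum_{|k|\le L+2}(\chi(A-k)-\chi(B-k))^2-P^*P$.
\end{proof}

The next lemma controls the parts of $f$ that lie far from the curve. Put $w(x):=1+(|x|-t)_+/\ell$.

\begin{lemma}\label{lem:tail}
If $L\ge1$ is an integer and $v\in C_c^\infty(-L,L)$, then
\[
\big\|e^B\one_{B\ge L+3}\,v(A)f\big\|^2+\big\|w(X)\one_{A\ge L+3}\,v(B)f\big\|^2\lesssim\sum_{k\ge1}e^{Ck}E_{s+k}+\cN_s .
\]
\end{lemma}
\begin{proof}
For $k\ge L$ we have $v(A)\chi(A-k)=v(B)\chi(B-k)=0$. Therefore
\begin{equation}\label{eq:off}
\|v(A)\chi(B-k)f\|+\|v(B)\chi(A-k)f\|\lesssim E_{s+k}^{1/2}.
\end{equation}
The Fourier transform of the function $v(A)$ is $O(\ell(1+\ell|\xi|)^{-K})$ for every $K$. Hence the operator $\one_{B\ge k+3}v(A)(1-\chi(B-k))$ has norm $O((e^{-k}h)^K)$ for every $K$, and
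\[
\|\one_{B\ge k+3}v(A)f\|\lesssim E_{s+k}^{1/2}+(e^{-k}h)^K\|f\| .
\]
Squaring and summing with the weights $e^{2k}$ bounds the first term.

For the second term, put $t_j=T(e^{s+L+2})+2^jc\ell$ for $j\ge0$, where $c>0$ is so small that $t_1\le T(e^{s+L+3})$. Let $k_j\ge L$ be the largest integer with $T(e^{s+k_j+2})\le t_j$. Then $1-\chi(A-k_j)$ is supported in $|x|\le t_j$. The convolution kernel of $v(B)$ is $O(e^s(1+e^s|x|)^{-K})$ for every $K$, so \eqref{eq:off} gives
\[
\|\one_{|x|\ge t_{j+1}}v(B)f\|\lesssim E_{s+k_j}^{1/2}+(2^{-j}h)^K\|f\| .
\]
On $t_{j+1}\le|x|\le t_{j+2}$ we have $w\lesssim2^j$. The maximality of $k_j$ and \eqref{eq:basic} give $2^j\lesssim e^{Ck_j}$. Squaring and summing with the weights $4^j$ finishes the proof.
\end{proof}

\subsection{Concentration near the critical curve}
We now combine the Poincar\'e--Wirtinger inequalities for $f$ and $\hat f$, with weights chosen so that they cancel to first order on the curve. What remains bounds $E_s$ in terms of strictly higher levels, with an error that is $o(h)$ times the mass.

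\begin{lemma}\label{lem:concentration}
We have
\[
E_s\lesssim\sum_{k\ge1}e^{Ck}E_{s+k}+\frac hs\,m_{s-6}+\cN_s .
\]
\end{lemma}
\begin{proof}
Let $\Phi\in C^3$ with $\Phi'>0$, and let $g$ vanish at two points where $\Phi$ takes consecutive integer values. Write $g=(\Phi')^{-1/2}\,G\circ\Phi$ and apply the Poincar\'e--Wirtinger inequality to $G$. Between the two points, this gives
\begin{equation}\label{eq:wirt}
\int|g'|^2\ge\int\Big(\pi^2(\Phi')^2+\frac{\Phi'''}{2\Phi'}-\frac34\Big(\frac{\Phi''}{\Phi'}\Big)^2\Big)|g|^2 .
\end{equation}
Let $v\in C_c^\infty(-4,4)$. On each half-line, we apply \eqref{eq:wirt} to $v(A)f$ with $\Phi=2\varphi$, and to the Fourier transform of $v(B)f$ with $\Phi=2\varphi^*-\beta\circ\log$. To do so, we first subtract the piecewise linear interpolants at the nodes. These have $H^1$ norm $O(e^{Cs}d)$, while the functions themselves have $H^1$ norm $O(e^{Cs}\|f\|_{N_0})$. The resulting errors are thus negligible.

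In the first case $\Phi'=2S$, and the last two terms in the bracket are $O(\ell^{-2})=O(e^{2s}h^2)$. In the second case $(\Phi')^2=4T^2+O(t\ell h/s)$, and the last two terms are $O(e^{-2s})=O(t\ell h^2)$. With
\[
z_1(r):=e^{2r},\qquad z_2(r):=\frac{T(e^{s+r})^2-t^2}{t\ell},
\]
we obtain
\begin{align}
\big\langle(z_1(B)-z_1(A))v(A)f,v(A)f\big\rangle&\ge-C\tfrac hs\,m_{s-4}-\cN_s,\label{eq:W1}\\
\big\langle(z_2(A)-z_2(B))v(B)f,v(B)f\big\rangle&\ge-C\tfrac hs\,m_{s-4}-\cN_s.\label{eq:W2}
\end{align}

Both $z_i$ are increasing. On $[-8,8]$ their derivatives are uniformly bounded and $z_i'\asymp1$, so $|z_i''|\le\gamma z_i'$ there for some $\gamma>0$ independent of $s$. Integrating twice, we get
\begin{equation}\label{eq:convex}
z_i(\tau)-z_i(\sigma)\le z_i'(\sigma)\,\frac{e^{\gamma(\tau-\sigma)}-1}{\gamma},\qquad\sigma,\tau\in[-8,8].
\end{equation}
Choose $0\le V\in C_c^\infty(-4,4)$ that is nondecreasing on $(-\infty,3]$, with $V>0$ and $V'>0$ on $[0,2]$. Put $v_i(r)=V(r)e^{\gamma r/2}z_i'(r)^{-1/2}$. Choose also a smooth nondecreasing $\varrho:\R\to[-8,8]$ that is constant near $\pm\infty$, with $\varrho(r)=r$ on $[-7,7]$ and $\varrho(r)\ge r$ for $r\le-7$. Let $\bar z_i=z_i\circ\varrho$, and define
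\[
Q:=v_1(A)\big(\bar z_1(B)-\bar z_1(A)\big)v_1(A)+v_2(B)\big(\bar z_2(A)-\bar z_2(B)\big)v_2(B).
\]
We have
\[
z_1(B)-\bar z_1(B)\le e^{2B}\one_{B\ge7},\qquad z_2(A)-\bar z_2(A)\le Cw(X)^2\one_{A\ge7}.
\]
So \eqref{eq:W1}, \eqref{eq:W2} and Lemma~\ref{lem:tail} yield
\begin{equation}\label{eq:Qlower}
\langle Qf,f\rangle\ge-C\sum_{k\ge1}e^{Ck}E_{s+k}-C\frac hs\,m_{s-4}-\cN_s .
\end{equation}

Let $q$ be the principal symbol of $Q$, and let $e_k=(\chi(\sigma-k)-\chi(\tau-k))^2$. We claim that
\begin{equation}\label{eq:symbol}
q\le-ce_0+C(e_1+e_2+e_3)
\end{equation}
for some $c>0$. Both sides are unchanged when $\sigma,\tau$ are replaced by $\varrho(\sigma),\varrho(\tau)$. It therefore suffices to prove this on $[-8,8]^2$, with $z_i$ in place of $\bar z_i$. There \eqref{eq:convex} gives
\[
q\le-\gamma^{-1}\big(e^{\gamma\tau}-e^{\gamma\sigma}\big)\big(V(\tau)^2-V(\sigma)^2\big).
\]
If $\sigma,\tau\le3$, the right-hand side is at most $-ce_0$, because $\chi'\lesssim e^{\gamma r}$ and $\chi'\lesssim(V^2)'$ on $(-\infty,3]$. If $\sigma,\tau\ge4$, then $q=e_0=0$. In the remaining case the segment between $\sigma$ and $\tau$ meets $[3,4]$, and then
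\[
q+ce_0\le C(\sigma-\tau)^2\le C'(e_1+e_2+e_3).
\]
This proves \eqref{eq:symbol}. By Lemma~\ref{lem:garding}(i),
\[
\langle Qf,f\rangle\le-cE_s+C(E_{s+1}+E_{s+2}+E_{s+3})+Ch^2m_{s-6}+\cN_s .
\]
Comparison with \eqref{eq:Qlower} completes the proof.
\end{proof}

\subsection{The phase obstruction}
We need the method of stationary phase for amplitudes in $H^1$. Put $I=\{\xi>0:|B|\le6\}$ and $J\alpha(\xi)=T'(\xi)^{1/2}\alpha(T(\xi))$. Then $J$ maps $L^2(\{x>0:|A|\le6\})$ isometrically onto $L^2(I)$.

\begin{lemma}\label{lem:phase}
If $\alpha\in H^1(\R)$ is supported in $\{x>0:|A|\le6\}$, then
\[
\Big\|\int e^{2\pi i(\varphi(x)-x\xi+\varphi^*(\xi))}\alpha(x)\,dx-e^{i\pi/4}J\alpha(\xi)\Big\|_{L^2(I)}\lesssim\sqrt h\,\big(\|\alpha\|+\ell\|\alpha'\|\big).
\]
\end{lemma}
\begin{proof}
Let $\alpha_1$ be a mollification of $\alpha$ at scale $\sqrt h\,\ell$. Then
\[
\|\alpha-\alpha_1\|\lesssim\sqrt h\,\ell\|\alpha'\|,\qquad \ell^2\|\alpha_1''\|\lesssim h^{-1/2}\ell\|\alpha'\|.
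\]
Both operators in the statement are contractions in $L^2$, so we may replace $\alpha$ by $\alpha_1$ on the left-hand side.

Put $z=T(\xi)$, and define $\rho$, with the sign of $x-z$, by
\[
\varphi(x)-x\xi+\varphi^*(\xi)=\varphi(x)-\varphi(z)-S(z)(x-z)=\frac{\rho^2}{2h}.
\]
In the region considered, $hS'\asymp\ell^{-2}$. Hence $\rho$ is a bounded and uniformly smooth function of $(x/\ell,z/\ell)$, with $\partial_x\rho\asymp-\partial_z\rho\asymp1/\ell$. Solving for $x=x(z,\rho)$, we write the integral as
\[
\int e^{i\pi\rho^2/h}\Gamma(\rho)\,d\rho,\qquad\Gamma(\rho)(\xi):=\alpha_1(x(z,\rho))\,\partial_\rho x(z,\rho),
\]
where $\Gamma$ is extended by zero. It is a smooth $L^2(I)$-valued function with uniformly bounded support, and $\sqrt h\,\Gamma(0)=J\alpha_1$. Put $Y=h^{-1/2}(\|\alpha\|+\ell\|\alpha'\|)$. Since $\partial_zx\asymp1$ and $d\xi\asymp e^s\ell^{-1}dz$, we have
\[
\|\Gamma(\rho)\|+\|\Gamma'(\rho)\|\lesssim Y,\qquad\|\Gamma''(\rho)\|\lesssim h^{-1/2}Y .
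\]
Write $\Gamma=\zeta\,\Gamma(0)+\Gamma_0$, where $\zeta$ is a fixed cutoff equal to $1$ near $0$. The first part contributes $(e^{i\pi/4}\sqrt h+O(h))\Gamma(0)$.

For the second part we use $\|\Gamma_0(\rho)\|\lesssim|\rho|Y$ and split the integral smoothly at $|\rho|\asymp\sqrt h$. The inner piece is $O(hY)$. After two integrations by parts, the outer piece is at most
\[
Ch^2Y\int_{\sqrt h}^\infty\big(\rho^{-3}+h^{-1/2}\rho^{-2}\big)\,d\rho\lesssim hY .\qedhere
\]
\end{proof}

Fix $v\in C_c^\infty(-2,2)$ with $v=1$ on $[0,1]$. The next lemma is where the condition on the shift is used.

\begin{lemma}\label{lem:obstruction}
We have $\|v(A)f\|^2+\|v(B)f\|^2\lesssim\eta^2$, where
\[
\eta^2:=h^{-1}\sum_{k\ge-4}e^{Ck}E_{s+k}+s^{-2}m_{s-6}+\cN_s .
\]
\end{lemma}
\begin{proof}
Choose $u\in C_c^\infty(-6,6)$ with $u=1$ on $[-5,5]$, and define
\[
g_\pm:=u_+(A)u_\pm(B)v(A)f,\qquad G_\pm:=u_+(B)u_\pm(A)v(B)f .
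\]
These functions have norm $O(m_{s-6}^{1/2})=O(s\eta)$. We remove their oscillation by writing
\[
g_\pm=e^{\pm2\pi i\varphi}\alpha_\pm,\qquad\widehat{G_\pm}=e^{\mp2\pi i\varphi^*}\tilde\alpha_\pm .
\]
Every application of Lemma~\ref{lem:garding}(ii) below has $L=2$ and gives $\|Pf\|\lesssim\sqrt h\,\eta$.

\emph{Step 1: the amplitudes vary slowly.} The function $e^{-s}(D\mp S(|X|))g_\pm$ equals $Pf+e^{-s}[D,u_+(A)]u_\pm(B)v(A)f$, where
\[
P=\pm\big(u_+(A)e^Bu_\pm(B)-e^Au_+(A)u_\pm(B)\big)v(A).
\]
The principal symbol of $P$ vanishes for $\sigma=\tau$, and the commutator term has norm $O(h\|v(A)f\|)$.

The same argument applies to $\ell^{-1}(X\mp T(|D|))G_\pm$. Here we use that $\ell^{-1}(|X|-t)u_\pm(A)$ and $\ell^{-1}(T(|D|)-t)u_+(B)$ are multipliers. Since $e^s\ell=1/h$, we conclude that
\begin{equation}\label{eq:slow}
\ell\|\alpha_\pm'\|+e^s\|\tilde\alpha_\pm'\|\lesssim h^{-1/2}\eta .
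\end{equation}

\emph{Step 2: the conditions at the nodes.} Write
\begin{equation}\label{eq:split}
v_+(A)f=g_++g_-+r,\qquad v_+(B)f=G_++G_-+\tilde r,
\end{equation}
where $r=u_+(A)(1-u(B))v(A)f$ and $\tilde r=u_+(B)(1-u(A))v(B)f$. Split $1-u$ into its parts on $(-\infty,-5]$ and $[5,\infty)$. Applying Lemma~\ref{lem:garding}(ii) to the first part and Lemma~\ref{lem:tail} to the second, and using $|x|/t\lesssim w(x)$, we find
\begin{equation}\label{eq:rem}
\|r\|+e^{-s}\|Dr\|+\|\tilde r\|+t^{-1}\|X\tilde r\|\lesssim\eta .
\end{equation}
Suppose that points $x_n$ have spacing $\asymp1/\kappa$ on a neighborhood of the support of $F\in H^1$. The fundamental theorem of calculus then gives
\begin{equation}\label{eq:trace}
\begin{aligned}
\|F\|^2&\lesssim\kappa^{-1}\sum_n|F(x_n)|^2+\kappa^{-2}\|F'\|^2,\\
\kappa^{-1}\sum_n|F(x_n)|^2&\lesssim\|F\|^2+\kappa^{-2}\|F'\|^2 .
\end{aligned}
\end{equation}
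By \eqref{eq:nodes}, we have $e^{\pm2\pi i\varphi(\lambda_n)}=(-1)^n$. Hence $|\alpha_++\alpha_-|\le|r|+Cd$ at the nodes. Using \eqref{eq:slow}, \eqref{eq:rem} and \eqref{eq:trace} with $\kappa=e^s$, we get
\begin{equation}\label{eq:rel1}
\|\alpha_++\alpha_-\|\lesssim\eta .
\end{equation}
Similarly, $e^{\mp2\pi i\varphi^*(\mu_n)}=(-1)^ne^{\mp i\pi\beta(\log\mu_n)}$. We repeat the argument with $\kappa=t\gtrsim\ell$ for the function $e^{-i\pi\beta(\log\xi)}\tilde\alpha_++e^{i\pi\beta(\log\xi)}\tilde\alpha_-$. Since $\beta(\log\xi)=\beta(s)+O(1/s)$ on $I$, the result is
\begin{equation}\label{eq:rel2}
\big\|e^{-i\pi\beta(s)}\tilde\alpha_++e^{i\pi\beta(s)}\tilde\alpha_-\big\|\lesssim\eta .
\end{equation}

\emph{Step 3: comparison of the two sides.} By parity, $\varepsilon g_-(-\,\cdot)=u_-(A)u_+(B)v(A)f$. So Lemma~\ref{lem:garding}(ii) gives
\[
\|G_+-g_+\|+\|G_--\varepsilon g_-(-\,\cdot)\|\lesssim\eta .
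\]
Apply Lemma~\ref{lem:phase} to $\alpha_+$ and to $\overline{\alpha_-}$. In view of \eqref{eq:slow}, we obtain
\begin{equation}\label{eq:rel3}
\|\tilde\alpha_+-e^{i\pi/4}J\alpha_+\|+\|\tilde\alpha_--\varepsilon e^{-i\pi/4}J\alpha_-\|\lesssim\eta .
\end{equation}
Substituting \eqref{eq:rel3} and \eqref{eq:rel1} in \eqref{eq:rel2} yields
\[
\big|e^{i\pi(1/4-\beta(s))}-\varepsilon e^{-i\pi(1/4-\beta(s))}\big|\,\|\alpha_+\|\lesssim\eta .
\]
The first factor equals $2|\sin\pi(\beta(s)-\theta_\pm)|$, and is bounded below by assumption. Thus $\|\alpha_+\|\lesssim\eta$. By \eqref{eq:rel1} and \eqref{eq:rel3}, the same bound holds for $\alpha_-$ and $\tilde\alpha_\pm$. The lemma now follows from \eqref{eq:split}, \eqref{eq:rem} and parity.
\end{proof}

\subsection{Summation over the levels}
\begin{proof}[Proof of Proposition~\ref{prop:sampling}]
It suffices to consider large $N$. For a large integer $s_1$ to be chosen, put
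\[
\mathcal M:=\sum_{s\ge s_1}e^{2Ns}m_s,\qquad\mathcal E:=\sum_{s\ge s_1}e^{2Ns}h_s^{-1}E_s .
\]
Both sums are finite because $f\in\cS_S$. The finitely many terms below level $s_1$ that occur in what follows are bounded by a multiple of $\|f\|^2$.

Multiply Lemma~\ref{lem:concentration} by $e^{2Ns}/h_s$ and sum over $s\ge s_1$. Since $h_{s+k}\le e^{Ck}h_s$, the terms from higher levels contribute at most $C\sum_{k\ge1}e^{(C-2N)k}\mathcal E$. For large $N$ this is at most $\mathcal E/2$. Hence, for some $K$,
\[
\mathcal E\le C_Ns_1^{-1}\mathcal M+C_{N,s_1}\cD_K .
\]
Next, we have $m_s\le\sum_{k\ge0}\big(\|v(A-k)f\|^2+\|v(B-k)f\|^2\big)$. So Lemma~\ref{lem:obstruction} gives
\[
\mathcal M\le C_N\big(\mathcal E+s_1^{-2}\mathcal M\big)+C_{N,s_1}\cD_K .
\]
Choosing $s_1$ large in terms of $N$, we conclude that $\mathcal M\lesssim\cD_K$. Therefore
\[
\|f\|_N^2\lesssim\mathcal M+\|f\|^2\lesssim\|f\|^2+|\cR f|_K^2+|\cR f|_K\|f\|_{N_0}.
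\]
For $N\ge N_0$, Young's inequality absorbs the last term.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
Proposition~\ref{prop:sampling} does not by itself show that the range is large. For this, we approximate the given pair by pairs that eventually coincide with the Radchenko--Viazovska nodes. Reversing the roles of the two pairs will then determine the index. The parity is fixed throughout.

\begin{lemma}\label{lem:limit}
Suppose that $(S,\Lambda,M)$ and $(S_j,\Lambda_j,M_j)$, $j\ge1$, belong to a uniform family, that $S_j\to S$ pointwise, and that the nodes converge termwise. Let $\cR$ and $\cR_j$ be the corresponding restriction maps.
\begin{itemize}
\item[(i)] The map $\cR$ has finite-dimensional kernel and closed range.
\item[(ii)] If $\cR$ is injective, then so is $\cR_j$ for large $j$.
\item[(iii)] If every $\cR_j$ is Fredholm of index $\iota$, then $\cR$ is Fredholm of index at least $\iota$.
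\end{itemize}
\end{lemma}
\begin{proof}
We first record a compactness property. Let $f_j\in\cS_{S_j}^\pm$, and suppose that $\|f_j\|$ is bounded and that $|\cR_jf_j|_K$ is bounded for each $K$. By Proposition~\ref{prop:sampling}, for each $N$ the norms $\|f_j\|_N$, formed with $S_j$, are bounded. By \eqref{eq:basic}, the sequence $(f_j)$ is then bounded in $\cS$, so a subsequence converges in $\cS$. Its limit $f$ lies in $\cS_S^\pm$ by Fatou's lemma, and $\cR_jf_j\to\cR f$ coordinatewise along the subsequence.

Applied with $\cR_j=\cR$, this shows that the $L^2$ unit ball of $\ker\cR$ is compact. So $\ker\cR$ has a finite orthonormal basis $e_1,\dots,e_m$. Put
\[
\cR_j'f:=\big(\cR_jf,\langle f,e_1\rangle,\dots,\langle f,e_m\rangle\big),
\]
and define $\cR'$ in the same way. Then $\cR'$ is injective, with range $\operatorname{ran}\cR\times\mathbb C^m$. We extend the norms $|\cdot|_K$ to the additional coordinates in any fixed way. We claim that there is a $K$ such that
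\begin{equation}\label{eq:below}
\|f\|\le K|\cR_j'f|_K\qquad\text{for all }j\ge K\text{ and }f\in\cS_{S_j}^\pm .
\end{equation}
If not, then for every $K$ there are $j\ge K$ and $f$ with $\|f\|=1$ and $|\cR_j'f|_K<1/K$. The compactness property then produces a nonzero element of $\ker\cR'$, which is impossible.

Assertion (ii) is immediate from \eqref{eq:below}. For the constant sequence $\cR_j=\cR$, inequality \eqref{eq:below} and Proposition~\ref{prop:sampling} show that $\cR'$ is a topological embedding. This gives (i).

In the situation of (iii), the map $\cR_j'$ has index $\iota-m$ and is injective for large $j$. Its range therefore has codimension $m-\iota$. Suppose that $\operatorname{ran}\cR'$ had larger codimension. Then some subspace $\mathcal V$ of dimension $m-\iota+1$ would meet $\operatorname{ran}\cR'$ only at $0$. On the other hand, $\mathcal V$ contains vectors $\cR_j'f_j$ with $|\cR_j'f_j|_0=1$. All norms on $\mathcal V$ are equivalent, so \eqref{eq:below} and the compactness property give a nonzero limit in $\mathcal V\cap\operatorname{ran}\cR'$. This contradiction shows that $\operatorname{codim}\operatorname{ran}\cR\le m-\iota$.
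\end{proof}

\begin{lemma}\label{lem:glue}
Let $\cR^0$ and $\cR^1$ be the restriction maps of two exactly critical pairs whose shifts lie in the same component of $\R\setminus(\theta_\pm+\Z)$. The two admissible functions may be different. If $\cR^1$ is Fredholm, then so is $\cR^0$, and $\operatorname{ind}\cR^0\ge\operatorname{ind}\cR^1$.
\end{lemma}
\begin{proof}
We mark the data of the two pairs by superscripts. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $j$, put $\zeta_j(s)=\zeta(s/j)$ and
\[
\log\ell_j=\zeta_j\log\ell^0+(1-\zeta_j)\log\ell^1,\qquad\beta_j=\zeta_j\beta^0+(1-\zeta_j)\beta^1 .
\]
The functions $\log\ell^i$ are $O(s)$ and have bounded derivatives of all positive orders. Hence $\ell_j$ satisfies the bounds in Definition~\ref{def:adm} uniformly in $j$. Also, $\beta_j^{(k)}=O(1/s)$ uniformly for $k=1,2,3$, and $\beta_j(s)$ stays in a compact part of the given component for large $s$.

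Define $T_j$ and $\varphi_j^*$ by integration, so that they agree with $T^0$ and $\varphi^{0*}$ on $[0,e^j]$. We make two corrections above level $2j$.

First, $T_j-T^1$ is eventually constant. Since $\int^\infty\ell^1=\infty$, we can make this constant zero by multiplying $\ell_j$ by $1+c\psi$. Here $|c|\le\frac12$, and $\psi$ is a smoothed indicator function of a sufficiently long interval, with derivatives bounded independently of $j$.

Now $2\varphi_j^*-2\varphi^{1*}$ is eventually constant. We make this constant an integer $k$ by adding $c'e^{-s'}\psi_1(e^{-s'}\xi)$ to $T_j(\xi)$. Here $0\le c'\le\frac12$, the function $\psi_1\in C_c^\infty(1,2)$ is fixed with integral $1$, and $s'$ is large. Since $e^{-s'}=o(\ell^1(s'))$, this correction also preserves the uniform bounds.

Let $S_j=T_j^{-1}$, and let $\varphi_j$ be the Young conjugate of $\varphi_j^*$. Keep a fixed, sufficiently long initial segment of the nodes of pair $0$, and define the remaining nodes by \eqref{eq:nodes} with $\varphi_j$ and $\beta_j$. We obtain a uniform family that converges to pair $0$ in the sense of Lemma~\ref{lem:limit}.

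Near infinity we have $S_j=S^1$, $\beta_j=\beta^1$, $2\varphi_j^*=2\varphi^{1*}+k$ and $2\varphi_j=2\varphi^1-k$. So for large $n$ the $n$th nodes of the new pair are $\lambda^1_{n+k}$ and $\mu^1_{n-k}$. Thus $\cR_j$ is defined on the same space as $\cR^1$, and arises from it by deleting finitely many coordinates and inserting equally many. It is therefore Fredholm with the same index. Lemma~\ref{lem:limit}(iii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider first $S(x)=x$ and $\lambda_n=\mu_n=\sqrt n$. On even functions the index is $-1$, by Theorem~\ref{thm:RV}(i). On odd functions the range is closed by Lemma~\ref{lem:limit}(i). By Theorem~\ref{thm:RV}(ii), it then has codimension $2$, and the kernel has dimension $1$. So the index is again $-1$.

For $k\in\Z$, take $\lambda_n=\sqrt n$, and $\mu_n=\sqrt{n+k}$ for large $n$. This pair has shift $k$. Its restriction map $\cR^{(k)}$ differs from the previous one in finitely many coordinates, and has index $k-1$.

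Now let $(\Lambda,M)$ be as in the theorem. The component of $\R\setminus(\theta_\pm+\Z)$ containing $b$ also contains the integer $k=\lfloor b-\theta_\pm\rfloor+1$. Lemma~\ref{lem:glue} with $\cR^0=\cR$ and $\cR^1=\cR^{(k)}$ shows that $\cR$ is Fredholm, with $\operatorname{ind}\cR\ge k-1$. We may therefore apply the lemma once more, with $\cR^0=\cR^{(k)}$ and $\cR^1=\cR$. This gives $k-1\ge\operatorname{ind}\cR$, and so $\operatorname{ind}\cR=\lfloor b-\theta_\pm\rfloor$.
\end{proof}

\end{document}
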